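\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\psd}{p_{\rm sd}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\one}{\mathbf 1}

\title{The random-cluster model with $0<q<1$: thermodynamic limit, uniqueness, and criticality of the self-dual point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the random-cluster model with cluster-weight $0<q<1$, for which the FKG inequality fails. At the self-dual point of $\Z^2$, we show that there is exactly one Gibbs measure, that it has no infinite cluster, and that its susceptibility is infinite. For every edge-weight, we show that the wired measures have a thermodynamic limit on every locally finite graph. On $\Z^d$ this limit is the only translation-invariant Gibbs measure and it varies continuously with the edge-weight, so that there is no first-order transition. The proofs combine:
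\begin{itemize}
\item a positivity theorem, valid on all graphs, which writes the wired partition function of a set $A$ as $\exp(-\sum_{U\subset A}\mu(U))$ with $\mu\ge0$;
\item two known results, the delocalization of the six-vertex model and the log-concavity of the Tutte polynomial.
\end{itemize}
The positivity theorem also gives the conjectured negative correlation of two edges whenever they share an endpoint, on every graph. This includes uniform forests and uniform connected subgraphs.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation}

The random-cluster model of Fortuin and Kasteleyn \cite{FK72} has an edge-weight $p\in(0,1)$ and a cluster-weight $q>0$. On the square lattice it is self-dual at
\[
\psd=\frac{\sqrt q}{1+\sqrt q}.
\]
Baxter's computations \cite{Bax73} predict a continuous phase transition at this point for $0<q\le4$, and a discontinuous one for $q>4$.

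For $q\ge1$ the prediction is now a theorem. The transition takes place at $\psd$ \cite{BD12}. Duminil-Copin, Sidoravicius and Tassion \cite{DST17} proved that it is continuous for $1\le q\le4$, and it is discontinuous for $q>4$ \cite{DGHMT21}. Convergence of the critical loops to conformal loop ensembles is the subject of the recent preprints \cite{OAI26a,ADHLM26}. This theory rests on the FKG inequality, which is needed even to define the infinite-volume measures as monotone limits.

For $q<1$ the inequality is false, and the first questions of the theory have remained open; see \cite[Section~3.9 and Chapter~4]{Gri06}. Do the finite-volume measures converge? Is the limit unique? Is there an infinite cluster at the self-dual point? The model is conjectured to be negatively correlated \cite{Kah00,Pem00,GW04}, and this conjecture has been the expected route to such results, but it is open as well.

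Comparison with Bernoulli percolation handles $p$ close to $0$ or $1$, and Beffara, Faipeur and Oke \cite{BFO25} have enlarged these ranges. Klausen and Kravitz \cite{KK26} excluded the coexistence of primal and dual infinite clusters in a half-plane, without FKG. Park \cite{Par26} studied wired trees. Finally, the preprint \cite{OAI26b} proves, for every $0<q<1$, that the self-dual Dobrushin interface in a smooth domain converges to a Schramm-Loewner Evolution. That theorem describes one curve in a bounded domain with two boundary arcs, whereas the questions above concern infinite volume and arbitrary boundary conditions.

In this article we answer the three questions at the self-dual point, for all $0<q<1$. For every other value of $p$, and in every dimension, we prove convergence of the wired measures and uniqueness among translation-invariant measures.

\subsection{Definition of the model and main statements}

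\subsubsection{The model and its self-dual point}

Let $G=(V,E)$ be a finite graph, possibly with loops and multiple edges. A configuration is a set $\omega\subset E$ of \emph{open} edges, and its \emph{clusters} are the connected components of $(V,\omega)$. If $k(\omega)$ is their number, the random-cluster measure is
\[
\phi_G[\omega]\ \propto\ p^{|\omega|}(1-p)^{|E\setminus\omega|}\,q^{k(\omega)}.
\]
Let $\Lambda_n$ be the subgraph of $\Z^d$ induced by $[-n,n]^d$, and let $\partial\Lambda_n$ be the set of its vertices having a neighbor outside. A \emph{boundary condition} $\xi$ is a partition of $\partial\Lambda_n$. The measure $\phi^\xi_{\Lambda_n}$ is that of the graph obtained by identifying the vertices in each block. The free and wired conditions, $\xi=0$ and $\xi=1$, are the finest and coarsest partitions.

We call a probability measure on configurations of $\Z^d$ a \emph{Gibbs measure} if, for every $n$, its restriction to $\Lambda_n$ is a mixture of the measures $\phi^\xi_{\Lambda_n}$. This class contains every weak limit of finite-volume measures and every solution of the DLR equations, whatever convention is used for connections through infinity.

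\begin{theorem}[The self-dual point is critical]\label{thm:sd}
Let $d=2$, $0<q<1$ and $p=\psd$. The measures $\phi^\xi_{\Lambda_n}$ converge, uniformly in $\xi$, to a measure $\phi$, which is the only Gibbs measure. Almost surely under $\phi$, neither the configuration nor its dual has an infinite cluster. Moreover, there is $C=C(q)$ such that for $|x|\ge2$ and $n\ge1$,
\[
\phi[0\lr x]\le\frac{C}{\log|x|}\qquad\text{and}\qquad \phi[0\lr\partial\Lambda_n]\ge\frac1{2n+2}.
\]
In particular, $\sum_x\phi[0\lr x]=\infty$.
\end{theorem}

Thus the properties {\bf P1}--{\bf P4} of \cite{DST17} (no infinite cluster, uniqueness, infinite susceptibility, no exponential decay) hold at $\psd$ in the whole range $0<q\le4$ predicted by Baxter.

\subsubsection{Infinite-volume measures for all $p$}

Let $G=(V,E)$ be locally finite and let $A\subset V$ be finite. The \emph{wired measure} $\phi^1_A$ is the random-cluster measure on the edges having an endpoint in $A$, with all vertices of $A^c$ identified.

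\begin{theorem}[Thermodynamic limit]\label{thm:limit}
Let $G$ be an infinite locally finite graph, $0<q<1$ and $p\in(0,1)$. As $A$ increases to $V$, the measures $\phi^1_A$ converge to a measure $\phi^1_p$ which does not depend on the exhaustion.
\end{theorem}

In particular, $\phi^1_p$ is invariant under the automorphisms of $G$.

\begin{theorem}[Uniqueness and absence of first-order transition]\label{thm:unique}
Let $G=\Z^d$ with $d\ge1$, and let $0<q<1$.
\begin{enumerate}
\item For every $p$, the measure $\phi^1_p$ is the only translation-invariant Gibbs measure. The measures on the tori $(\Z/n\Z)^d$ converge to it. If $d=2$, so do the free measures $\phi^0_{\Lambda_n}$.
\item The $\phi^1_p$-probability of any local event is a locally Lipschitz function of $p\in(0,1)$, and the free energy is continuously differentiable in $p$.
\item If $\phi^1_p[0\lr\infty]=0$, then $\phi^1_p$ is the only Gibbs measure.
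\end{enumerate}
\end{theorem}

Write $\mathsf C$ for the cluster of the origin, and set $\theta(p)=\phi^1_p[|\mathsf C|=\infty]$ and $\chi(p)=\phi^1_p[\,|\mathsf C|\,\one_{|\mathsf C|<\infty}]$.

\begin{corollary}[Continuity at the self-dual point]\label{cor:cont}
On $\Z^2$, for $0<q<1$, one has $\theta(p)\to0$ and $\chi(p)\to\infty$ as $p\to\psd$, from either side.
\end{corollary}

\begin{remark}
We do not prove that $\psd$ is the \emph{only} critical point: monotonicity of $\theta$ in $p$, and with it the equality $p_c=\psd$, remain open for general $q<1$. Nor do we prove the crossing estimate {\bf P5} of \cite{DST17}. The logarithmic bound of Theorem~\ref{thm:sd} is not expected to be sharp.
\end{remark}

\subsubsection{A substitute for the FKG inequality}

The three theorems rely on a statement about finite graphs, in which the edge-weights $p_e\in[0,1)$ may depend on the edge. Let $\mathbf E$ be the expectation for independent percolation with these parameters. For $A\subset V$, let $k_A(\omega)$ be the number of clusters contained in $A$, and set
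\[
Z(A)=\mathbf E\big[q^{k_A(\omega)}\big].
\]
This is the partition function of $\phi^1_A$. By M\"obius inversion, there are unique real numbers $\mu(U)$, indexed by the non-empty sets $U\subset V$, such that
\begin{equation}\label{eq:mu}
Z(A)=\exp\Big(-\sum_{U\subset A}\mu(U)\Big)\qquad\text{for all }A\subset V.
\end{equation}

\begin{theorem}[Positivity]\label{thm:pos}
If $0<q<1$, then $\mu(U)\ge0$ for every finite graph, all edge-weights, and every $U$.
\end{theorem}

The model to keep in mind is the uniform spanning tree. There the normalized partition function is a determinant, and \eqref{eq:mu} holds with $\mu(U)$ the mass of the random walk loops whose range is $U$. Theorem~\ref{thm:pos} says that a positive measure of this kind exists for all $q<1$, although there is no determinant.

The proof writes $Z$ as a hard-core gas with negative activities. It then uses the theory of such gases due to Shearer \cite{She85} and Scott and Sokal \cite{SS05}. For $q=0$, a representation of this type underlies the cluster-popping algorithm \cite{GP14,GJ19}, which suggested our approach.

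One consequence is that wiring more vertices to the boundary increases the probability that a given vertex is connected to it (Lemma~\ref{lem:conseq}). The abstract of \cite{OAI26b} mentions finite comparisons of connection probabilities for $q<1$. We have not compared them with ours, and we claim no priority for this consequence or for the closely related Corollary~\ref{cor:neg} below. No result of \cite{OAI26b} is used here.

\subsection{Applications to negative correlation and forests}

The negative correlation conjecture asserts that $\phi_G[e,f\text{ open}]\le\phi_G[e\text{ open}]\,\phi_G[f\text{ open}]$ for distinct edges when $q<1$. It is known for special classes of graphs, such as series-parallel ones (see \cite{Wag08}), and in general up to a factor $2$ \cite{BH20}.

\begin{corollary}\label{cor:neg}
Let $G$ be a finite graph with edge-weights in $(0,1)$, and let $0<q<1$. If $F_1$ and $F_2$ are disjoint connected sets of edges having a vertex in common, then
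\[
\phi_G[F_1\cup F_2\text{ open}]\le\phi_G[F_1\text{ open}]\,\phi_G[F_2\text{ open}].
\]
In particular, adjacent edges are negatively correlated. The same holds for weighted uniform spanning forests and, if $G$ is connected, for weighted uniform connected spanning subgraphs. If $F_1$ and $F_2$ have no common vertex, the inequality for $\phi_G$ holds with an extra factor $1/q$.
\end{corollary}

The \emph{arboreal gas} gives weight $\beta^{|\omega|}$ to each spanning forest. Its wired version in $A$ is defined on the graph in which $A^c$ is identified to a point. In the absence of monotonicity, its infinite-volume measures have been studied along subsequences \cite{BCHS21,HH24}.

\begin{corollary}\label{cor:forest}
For every $\beta>0$ and every infinite locally finite graph, the wired arboreal gas in $A$ converges as $A$ increases to $V$, and the limit does not depend on the exhaustion.
\end{corollary}

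\section{Preliminaries}

From now on, $0<q<1$.

\subsection{Background on the random-cluster model}

We use the following standard facts, which hold for all $q>0$ \cite{Gri06}.

\paragraph{Finite energy and boundary conditions.} Given all other edges, an edge is open with probability $p$ or $p/(p+q(1-p))$. Changing $\xi$ to the wired condition lowers the number of clusters by at most $|\partial\Lambda_n|$, so that
\begin{equation}\label{eq:bc}
\phi^\xi_{\Lambda_n}[\omega]\le q^{-|\partial\Lambda_n|}\,\phi^1_{\Lambda_n}[\omega].
\end{equation}
By the theorem of Burton and Keane \cite{BK89}, a translation-invariant measure on $\Z^2$ with finite energy has almost surely at most one infinite cluster. The same is then true of the dual configuration.

\paragraph{Duality and loops.} Planar duality exchanges free and wired measures and maps $p$ to $p^*$, where $pp^*=q(1-p)(1-p^*)$. The vertices of the medial lattice are the midpoints of the edges of $\Z^2$, and its faces are the primal and dual vertices. A configuration is encoded by the interfaces between its primal and dual clusters. These run along the medial lattice and turn at every medial vertex. After rounding the corners, they are disjoint simple curves, each with a primal cluster on one side and a dual cluster on the other. On a planar graph, Euler's formula shows that the weight of a configuration at $\psd$ is proportional to $\sqrt q^{\,\#\text{loops}}$.

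\subsection{Two external inputs}

\paragraph{The six-vertex model.} Let $N$ be even and let $\mathbb T_N$ be the $N\times N$ square-lattice torus. A six-vertex configuration orients the edges so that two arrows enter each vertex. Its weight is $\mathbf c$ to the power of the number of vertices whose two incoming arrows are collinear. It is \emph{balanced} if the net flux of arrows through every horizontal and every vertical cycle of faces is zero. It then defines, up to a constant, a height function $h$ on the faces, which changes by $\pm1$ across each edge according to its arrow. Write $\mathbb E^{\rm 6V}_N$ for the expectation over balanced configurations.

\begin{theorem}[Duminil-Copin, Karrila, Manolescu and Oulamara \cite{DKMO24}]\label{thm:6v}
For $1\le\mathbf c\le2$ there is $c>0$ such that, for all even $N$ and all faces $x,y$ at distance $d(x,y)\ge2$,
\[
\mathbb E^{\rm 6V}_N\big[(h(x)-h(y))^2\big]\ge c\log d(x,y).
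\]
\end{theorem}

\paragraph{Concentration.} The next statement is a combination of results of Br\"and\'en and Huh \cite{BH20} and of Cryan, Guo and Mousa \cite{CGM21}. It is used only for Theorem~\ref{thm:unique} and Corollary~\ref{cor:cont}.

\begin{proposition}\label{prop:conc}
There is a universal $c>0$ with the following property. If $G$ has $m$ edges, and $f$ changes by at most $L$ when the state of one edge is changed, then
\[
\phi_G\big[\,|f-\phi_G[f]|\ge u\,\big]\le2\exp\big(-cu^2/(mL^2)\big)\qquad\text{for all }u\ge0.
\]
\end{proposition}

\begin{proof}
Let ${\rm rk}(\omega)=|V|-k(\omega)$. For $q\le1$, the polynomial $\sum_\omega q^{-{\rm rk}(\omega)}y^{m-|\omega|}\prod_{e\in\omega}x_e$ is Lorentzian \cite[Theorem~4.10]{BH20}. This property is preserved by positive rescaling of the variables and by polarization, and for homogeneous polynomials it is equivalent to strong log-concavity \cite[Sections~2 and~3]{BH20}. Hence the following law on $m$-element subsets of $E\sqcup\{1,\dots,m\}$ is strongly log-concave: sample $\omega$ from $\phi_G$, and add $m-|\omega|$ uniformly chosen elements of $\{1,\dots,m\}$.

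The concentration inequality of \cite{CGM21} states that, under a strongly log-concave law on $m$-element sets, a function which changes by at most $L'$ when one element is exchanged for another deviates from its mean by $u$ with probability at most $2\exp(-c'u^2/(mL'^2))$, with $c'$ universal. An exchange modifies $\omega$ on at most two edges, so we may take $L'=2L$.
\end{proof}

\section{Proof of Theorems~\ref{thm:pos} and~\ref{thm:limit}}

\subsection{A hard-core gas with negative activities}

\begin{lemma}\label{lem:gas}
There are numbers $a(C)\ge0$, indexed by the non-empty sets $C\subset V$, such that for every $A\subset V$,
\begin{equation}\label{eq:gas}
Z(A)=\sum_{\mathcal F}\ \prod_{C\in\mathcal F}\big(-a(C)\big),
\end{equation}
where $\mathcal F$ ranges over the families of pairwise disjoint non-empty subsets of $A$, including the empty family.
\end{lemma}

\begin{proof}
Loops of $G$ do not affect $k_A$, so we delete them. Set
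\[
t=1-q,\qquad w_e=\frac1{1-p_e},\qquad v_e=w_e-1,\qquad b_x=\prod_{e\ni x}(1-p_e).
\]
We write $w^F$ for $\prod_{e\in F}w_e$, and similarly for $v$ and $b$. Let $E(B)$ be the set of edges with both endpoints in $B$, and let $k(B,F)$ be the number of components of the graph $(B,F)$.

Expand $q^{k_A}=(1-t)^{k_A}$ by choosing a subset of the clusters contained in $A$, and let $B$ be the union of the chosen clusters. A set $B$ is a union of clusters when the edges between $B$ and $B^c$ are closed. This has probability $b^B(w^{E(B)})^2$. Independently, the set of open edges in $E(B)$ equals $F$ with probability $v^F/w^{E(B)}$. Therefore
\[
Z(A)=\sum_{B\subset A}b^B\,w^{E(B)}\sum_{F\subset E(B)}v^F(-t)^{k(B,F)}.
\]
Since $w_e=1+v_e$, we have $w^{E(B)}v^F=w^F\sum_{F\subset H\subset E(B)}v^H$. This gives
\[
Z(A)=\sum_{B\subset A}\ \sum_{H\subset E(B)}b^B\,v^H\,T(B,H),\qquad\text{where}\quad T(B,H)=\sum_{F\subset H}w^F(-t)^{k(B,F)}.
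\]
Each summand is a product over the connected components of $(B,H)$. Grouping the terms according to the vertex sets of these components, we obtain \eqref{eq:gas} with
\[
a(C)=-b^C\sum_{\substack{H\subset E(C)\\ (C,H)\text{ connected}}}v^H\,T(C,H).
\]

It remains to check that $T(\Gamma)\le0$ for every connected multigraph $\Gamma$ with weights $w_e\ge1$. We use induction on the number of edges. A single vertex has $T=-t$. If $e$ is an edge of $\Gamma$, then
\[
T(\Gamma)=\begin{cases}(1+w_e)\,T(\Gamma\setminus e)&\text{if $e$ is a loop,}\\
(w_e-t)\,T(\Gamma/e)&\text{if $e$ is a bridge,}\\
T(\Gamma\setminus e)+w_e\,T(\Gamma/e)&\text{otherwise.}\end{cases}
\]
All graphs on the right are connected, and all coefficients are positive because $t<1\le w_e$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pos}}

The function $Z$ is positive by its definition. Given Lemma~\ref{lem:gas}, the theorem is therefore an instance of the results of Scott and Sokal \cite{SS05} on the Mayer series at negative fugacity. We include a direct argument.

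We use induction on the size of the set. Fix a non-empty $W\subset V$, and assume that $\mu(U)\ge0$ for all proper subsets $U$ of $W$. Pick $x\in W$ and let $W'=W\setminus\{x\}$.

The functions $A\mapsto\one_{U\subset A}$, for $U\subset W'$ possibly empty, form a basis of the real functions on subsets of $W'$. Let $\mathcal K$ be the cone of their non-negative linear combinations. It is closed, and it is stable under products since $\one_{U\subset A}\one_{U'\subset A}=\one_{U\cup U'\subset A}$. Expanding in power series, we see that $f\in\mathcal K$ implies $e^f\in\mathcal K$. If in addition $f<1$ everywhere, then $-\log(1-f)\in\mathcal K$.

In \eqref{eq:gas}, at most one member of $\mathcal F$ contains $x$. Hence, for $A\subset W'$,
\[
\frac{Z(A\cup\{x\})}{Z(A)}=1-f(A),\qquad f(A)=\sum_{C:\ x\in C\subset W}a(C)\,\one_{C\setminus\{x\}\subset A}\,\frac{Z(A\setminus C)}{Z(A)}.
\]
By \eqref{eq:mu},
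\[
\frac{Z(A\setminus C)}{Z(A)}=\exp\Big(\sum_{U\subset W',\ U\cap C\ne\emptyset}\mu(U)\,\one_{U\subset A}\Big),
\]
which belongs to $\mathcal K$ by the induction hypothesis. Since $a\ge0$, we get $f\in\mathcal K$. Since $Z>0$, we have $f<1$. It follows that
\[
\sum_{U\subset W'}\mu(U\cup\{x\})\,\one_{U\subset A}=-\log\big(1-f(A)\big)
\]
belongs to $\mathcal K$. Its coefficient at $U=W'$ is $\mu(W)$, which is thus non-negative. \qed

\subsection{Consequences for wired measures}

The number $Z(A)$ depends only on the edges having an endpoint in $A$, and it is unchanged if vertices outside $A$ are identified. By M\"obius inversion, the same is true of $\mu(U)$, with $U$ in place of $A$. In particular, $\mu(U)$ is well defined and non-negative for every finite non-empty subset $U$ of a locally finite graph.

The measure $\phi^1_A$ has density $q^{k_A}/Z(A)$ with respect to independent percolation. On a finite graph, both $\phi^1_V$ and $\phi^1_{V\setminus\{y\}}$ coincide with $\phi_G$, for any vertex $y$, because $k=k_V=k_{V\setminus\{y\}}+1$.

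For a finite set of edges $F$, let $K(F)$ be the set of their endpoints. Let $Z^F$ and $\mu^F$ be the quantities obtained by setting $p_e=0$ for $e\in F$.

\begin{lemma}\label{lem:conseq}
Let $A$ and $B$ be finite sets of vertices, and let $x\in A$.
\begin{enumerate}
\item One has
\begin{equation}\label{eq:mass}
\sum_{U:\ x\in U\subset A}\mu(U)=\log\Big(\frac1q-\Big(\frac1q-1\Big)\phi^1_A[x\lr A^c]\Big)\le\log\frac1q.
\end{equation}
\item If $A\subset B$, then $\phi^1_B[x\lr B^c]\le\phi^1_A[x\lr A^c]$.
\item If $K(F)\subset A$, then
\begin{equation}\label{eq:closed}
\phi^1_A[F\text{ closed}]=\prod_{e\in F}(1-p_e)\cdot\exp\Big(\sum_{U\subset A,\ U\cap K(F)\ne\emptyset}\big(\mu(U)-\mu^F(U)\big)\Big).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:mass} equals $\log(Z(A\setminus\{x\})/Z(A))$. Now $k_{A\setminus\{x\}}$ equals $k_A$ if $x\lr A^c$, and $k_A-1$ otherwise. This proves the first item. The second follows from it, since the sum in \eqref{eq:mass} increases with $A$ by Theorem~\ref{thm:pos}. For the third, the probability equals $\prod_{e\in F}(1-p_e)\,Z^F(A)/Z(A)$, and $\mu^F(U)=\mu(U)$ when $U$ avoids $K(F)$.
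\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Theorem~\ref{thm:pos} and \eqref{eq:mass}, the series $\sum\mu(U)$ and $\sum\mu^F(U)$, taken over all finite sets $U$ meeting $K(F)$, have non-negative terms and are bounded by $|K(F)|\log(1/q)$. The sum in \eqref{eq:closed} is therefore a partial sum of an absolutely convergent series, and it converges as $A$ increases to $V$. By inclusion-exclusion, the probabilities of all local events converge.
\end{proof}

The proof shows slightly more: for each local event and each $\varepsilon>0$, the probabilities under $\phi^1_A$ and $\phi^1_p$ differ by at most $\varepsilon$ as soon as $A$ contains a suitable finite set.

The bound $\log(1/q)$ in \eqref{eq:mass} holds on every graph. When the finite sets already exhaust it, no mass is left for sets that reach the boundary. This is the reason for the following criterion.

\begin{proposition}\label{prop:crit}
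On $\Z^d$, assume that $\inf_A\phi^1_A[0\lr A^c]=0$, the infimum being over finite sets containing $0$. Then $\phi^\xi_{\Lambda_n}$ converges to $\phi^1_p$ on local events, uniformly in $\xi$, and $\phi^1_p$ is the only Gibbs measure.
\end{proposition}

\begin{proof}
Fix a finite set of edges $F$, take $n$ large, and let $A$ be the vertex set of $\Lambda_{n-1}$. Let $G_\xi$ be the graph obtained from $\Lambda_n$ by the identifications $\xi$, and let $\mu_\xi$ and $\mu_\xi^F$ be its coefficients. They agree with $\mu$ and $\mu^F$ on subsets of $A$. Apply \eqref{eq:closed} once to $A$, and once to the full vertex set of $G_\xi$. We find
\[
\Big|\log\frac{\phi^\xi_{\Lambda_n}[F\text{ closed}]}{\phi^1_A[F\text{ closed}]}\Big|\le\sum_{x\in K(F)}\ \sum_{U\ni x,\ U\not\subset A}\big(\mu_\xi(U)+\mu^F_\xi(U)\big).
\]
By \eqref{eq:mass}, used in $G_\xi$ and in $A$,
\[
\sum_{U\ni x,\ U\not\subset A}\mu_\xi(U)\le\log\frac1q-\sum_{U:\ x\in U\subset A}\mu(U)=-\log\big(1-(1-q)\,\phi^1_A[x\lr A^c]\big).
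\]
The right side does not depend on $\xi$. It tends to $0$ as $n\to\infty$, by the assumption, translation invariance and the second item of Lemma~\ref{lem:conseq}.

The same bound holds for $\mu^F_\xi$, with $\phi^1_A[x\lr A^c\mid F\text{ closed}]$ on the right. This also tends to $0$, since finite energy bounds $\phi^1_A[F\text{ closed}]$ from below. Uniform convergence follows. Uniqueness is then immediate from the definition of a Gibbs measure.
\end{proof}

\section{Proof of Theorem~\ref{thm:sd}}

In this section $d=2$ and $p=\psd$. For distinct $x,y\in\Z^2$, define
\[
\eta(x,y)=\inf\big\{\phi^1_A[x\lr A^c]:\ A\text{ finite},\ x\in A,\ y\notin A\big\}.
\]
This is positive by finite energy. It is symmetric in $x$ and $y$, because a point reflection of $\Z^2$ exchanges them. The main step is the following estimate.

\begin{proposition}\label{prop:eta}
There is $C=C(q)$ such that $\eta(x,y)\le C/\log|x-y|$ whenever $|x-y|\ge2$.
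\end{proposition}

The idea is that a vertex has probability at least $\eta$ of being connected to any wired loop around it that excludes $y$. So few loops separate $x$ from $y$ unless $\eta$ is small, whereas delocalization of the six-vertex model requires many. Glazman and Lammers \cite{GL25} deduced continuity from delocalization for $1\le q\le4$, using the FKG inequality. In the opposite direction, Lis \cite{Lis21} deduced delocalization from continuity.

\subsection{An input from the six-vertex model}

We view $\mathbb T_N$ as a quotient of the medial lattice, so that its faces are alternately primal and dual vertices. A loop configuration on $\mathbb T_N$ is a choice, at each vertex, of one of the two ways to turn. It is equivalent to a configuration $\omega$ on the primal graph of the torus.

The non-contractible loops are parallel, and they cut the torus into annuli whose boundary clusters are alternately primal and dual. Their number is therefore even, say $2j(\omega)$. Let $\ell(\omega)$ be the number of contractible loops, and define a probability measure, with expectation $\mathbb E_N$, by
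\[
\mathbb P_N[\omega]\ \propto\ \sqrt q^{\,\ell(\omega)}\binom{2j(\omega)}{j(\omega)}.
\]
It is invariant under the translations of the primal lattice. Changing one edge affects at most two loops, so it has finite energy, uniformly in $N$.

Fix $x\ne y$ in $\Z^2$ and a path $\pi$ of adjacent medial faces from $y$ to $x$. Take $N$ large enough for $\pi$ to embed in the torus. Each contractible loop bounds a disc. Let $N_x$ be the number of those whose disc contains $x$ but not $y$, and define $N_y$ symmetrically. For a loop $\gamma$ with a chosen orientation, let $i_\gamma$ be its algebraic intersection number with $\pi$. Set
\[
M=\sum_{\gamma\text{ non-contractible}}|i_\gamma|.
\]

\begin{lemma}\label{lem:bkw}
For $\mathbf c=\sqrt{2+\sqrt q}$,
\[
\mathbb E^{\rm 6V}_N\big[(h(x)-h(y))^2\big]\le\frac4q\,\mathbb E_N[N_x+N_y]+\mathbb E_N[M^2].
\]
\end{lemma}

\begin{proof}
We use the correspondence of Baxter, Kelland and Wu \cite{BKW76}. Write $\sqrt q=2\cos\lambda$ with $\lambda\in(0,\pi/2)$. Consider configurations of oriented loops, with weight $e^{\mathrm i\lambda/4}$ for each left turn and $e^{-\mathrm i\lambda/4}$ for each right turn. Keep only those whose arrows are balanced. Contractible loops carry no flux, so this means that exactly $j$ of the $2j$ non-contractible loops run in each direction.

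First sum over the loop configurations with given arrows. A vertex with collinear incoming arrows can be split in two ways, with total weight $2\cos(\lambda/2)=\mathbf c$. Any other vertex can be split in one way, with weight $1$. We obtain the balanced six-vertex model.

Next sum over the orientations of given loops. A contractible loop has weight $e^{\pm\mathrm i\lambda}$ according to its orientation. A non-contractible loop has zero total turning, and so has weight $1$. We obtain $\mathbb P_N$.

Choose reference orientations, counterclockwise for contractible loops and common to all non-contractible ones. Let $s_\gamma=\pm1$ compare the orientation of $\gamma$ with the reference. Up to a global sign, $h(x)-h(y)=\sum_\gamma s_\gamma i_\gamma$. Given the loops, the normalized complex weights of the signs factorize as follows.
\begin{itemize}
\item The signs of contractible loops are independent, with mean $\mathrm i\tan\lambda$.
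\item The signs of non-contractible loops are independent of these, and are uniformly distributed among the choices with sum zero. In particular they have mean zero.
\end{itemize}
The conditional second moment of $\sum_\gamma s_\gamma i_\gamma$ is therefore
\[
(1+\tan^2\lambda)\sum_{\gamma\text{ contr.}}i_\gamma^2-\tan^2\lambda\,\Big(\sum_{\gamma\text{ contr.}}i_\gamma\Big)^2+R,\qquad\text{with }0\le R\le M^2.
\]
For a contractible loop, $i_\gamma^2$ equals $1$ if its disc contains exactly one of $x$ and $y$, and $0$ otherwise. Since $1+\tan^2\lambda=4/q$, the claim follows by dropping the negative term.
\end{proof}

\subsection{Counting loops}

\begin{lemma}\label{lem:geom}
One has $\mathbb E_N[N_x]\le2/\eta(x,y)$, and the same bound holds for $N_y$.
\end{lemma}

\begin{proof}
Call a contractible loop \emph{primal} if the cluster along its inner side is primal. The loops counted by $N_x$ are nested, their types alternate, and the innermost one is primal. Let $\gamma_1,\gamma_2,\dots$ be the primal ones, listed from the outside in. Then $N_x$ is at most twice their number.

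Condition on $\gamma_k=\gamma$, and on the edges whose midpoints are on or outside $\gamma$. The event $\{\gamma_k=\gamma\}$ is determined by these edges. The primal vertices bordering $\gamma$ from the inside are connected to one another by open edges already revealed. Let $A$ be the set of the other primal vertices inside $\gamma$. No edge having an endpoint in $A$ has been revealed.

The unrevealed edges affect the weight only through the factor $\sqrt q$ for each loop inside $\gamma$. By Euler's formula, the conditional law of the edges meeting $A$ is thus $\phi^1_A$. Here we lift the disc of $\gamma$ to the plane, choosing the lift that contains $x$. Then $A$ becomes a finite subset of $\Z^2$ which does not contain $y$.

Consequently, with conditional probability at least $\eta(x,y)$, the vertex $x$ belongs to the cluster bordering $\gamma$; this is automatic if $x\notin A$. In that case no loop inside $\gamma$ surrounds $x$. So $\gamma_k$ exists with probability at most $(1-\eta(x,y))^{k-1}$, and we sum over $k$.
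\end{proof}

\begin{lemma}\label{lem:nc}
One has $\limsup_{N\to\infty}\mathbb E_N[M^2]\le1$.
\end{lemma}

\begin{proof}
Pass to a subsequence which realizes the upper limit and along which $\mathbb P_N$ converges to a measure $\mathbb P$ on configurations of $\Z^2$. This measure is translation-invariant and has finite energy. Almost surely, it has at most one infinite cluster and at most one infinite dual cluster.

It follows that there is at most one infinite interface. Indeed, two of them would cut the plane into three regions, each containing an infinite primal or dual cluster, and two of these clusters would have the same type.

Let $\Lambda$ be a square containing $\pi$ in its interior. The interfaces restricted to $\Lambda$ consist of closed loops and of arcs from boundary to boundary. Let $M_\Lambda$ be the number of arcs which separate $x$ from $y$ in $\Lambda$. It is a local function, bounded by the length of $\pi$. An arc has intersection number $\pm1$ with $\pi$ if it separates $x$ from $y$, and $0$ otherwise. For large $N$, a non-contractible loop meets $\Lambda$ only in such arcs. Hence $M\le M_\Lambda$, and
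\[
\limsup_N\mathbb E_N[M^2]\le\mathbb E[M_\Lambda^2].
\]
Almost surely under $\mathbb P$, when $\Lambda$ is large, every finite loop meeting $\pi$ lies inside $\Lambda$, and all the crossings of $\pi$ by the infinite interface lie on a single arc. Then $M_\Lambda\le1$. We conclude by dominated convergence as $\Lambda$ increases to the plane.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:eta}]
The weight $\mathbf c=\sqrt{2+\sqrt q}$ belongs to $[1,2]$, so Theorem~\ref{thm:6v} applies. Combine it with Lemmas~\ref{lem:bkw}, \ref{lem:geom} and~\ref{lem:nc}, and let $N\to\infty$ with $x$ and $y$ fixed. This gives
\[
c\log|x-y|\le\frac{16}{q\,\eta(x,y)}+1.
\]
Since $\eta\le1$, the proposition follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:sd}]
We have $\inf_A\phi^1_A[0\lr A^c]\le\eta(0,y)$ for every $y\ne0$, and the right side tends to $0$ as $|y|\to\infty$. Proposition~\ref{prop:crit} then gives uniform convergence to $\phi=\phi^1_{\psd}$, and uniqueness. The measure $\phi$ is invariant under the symmetries of $\Z^2$. It is also self-dual, since the duals of the free measures are wired measures.

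Let $A$ be a finite set with $0\in A$ and $x\notin A$, and let $n$ be large. On the finite graph $\Lambda_n$, the free measure coincides with $\phi^1_B$, where $B$ is the set of all vertices other than $x$. The second item of Lemma~\ref{lem:conseq} yields
\[
\phi^0_{\Lambda_n}[0\lr x]\le\phi^1_A[0\lr A^c].
\]
The event $\{0\lr x\}$ is an increasing union of local events, so the inequality passes to $\phi$. Taking the infimum over $A$, we get $\phi[0\lr x]\le\eta(0,x)\le C/\log|x|$.

By translation invariance and the Cauchy-Schwarz inequality, and then by uniqueness of the infinite cluster,
\[
\phi[0\lr\infty]^2\le\frac1{|\Lambda_n|^2}\sum_{x,y\in\Lambda_n}\phi[x\lr\infty,\ y\lr\infty]\le\frac1{|\Lambda_n|^2}\sum_{x,y\in\Lambda_n}\phi[x\lr y].
\]
The right side tends to $0$, so there is no infinite cluster. By self-duality, there is no infinite dual cluster either.

Finally, self-duality and invariance under rotation by $\pi/2$ show that $[0,n+1]\times[0,n]$ is crossed horizontally with probability $1/2$. A crossing starts at one of the $n+1$ vertices of the left side, whence $\phi[0\lr\partial\Lambda_n]\ge1/(2n+2)$. Since $\sum_{x\in\partial\Lambda_n}\phi[0\lr x]\ge\phi[0\lr\partial\Lambda_n]$, the susceptibility is infinite.
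\end{proof}

\section{Proofs of the other statements}

\subsection{Proof of Theorem~\ref{thm:unique}}

The first item follows the principle that Gaussian concentration forces uniqueness of the equilibrium state; compare \cite{CMRU20}.

Let $g$ be a function of the edges of $\Lambda_r$. For $n\ge2r$, let $g_n$ be the average of its translates by the vectors of $\Lambda_{n-r}$. Below, constants depend on $g$, $d$ and $q$. Changing one edge changes $g_n$ by at most $Cn^{-d}$. Proposition~\ref{prop:conc} therefore gives, for all $\xi$ and $p$,
\begin{equation}\label{eq:tail}
\phi^\xi_{\Lambda_n}\big[\,|g_n-\phi^\xi_{\Lambda_n}[g_n]|\ge u\,\big]\le2e^{-cu^2n^d}.
\end{equation}
Take $u=C'/\sqrt n$, with $C'$ so large that $2e^{-cu^2n^d}(1+q^{-|\partial\Lambda_n|})<1$ for all $n$. By \eqref{eq:tail} and \eqref{eq:bc}, with positive $\phi^\xi_{\Lambda_n}$-probability, $g_n$ is within $u$ of both $\phi^\xi_{\Lambda_n}[g_n]$ and $\phi^1_{\Lambda_n}[g_n]$. Hence
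\begin{equation}\label{eq:avg}
\sup_\xi\big|\phi^\xi_{\Lambda_n}[g_n]-\phi^1_{\Lambda_n}[g_n]\big|\le\frac{2C'}{\sqrt n}.
\end{equation}
All but a vanishing fraction of the translates are far from the boundary. The observation following the proof of Theorem~\ref{thm:limit} thus gives $\phi^1_{\Lambda_n}[g_n]\to\phi^1_p[g]$.

\paragraph{First item.} If $\phi$ is a translation-invariant Gibbs measure, then $\phi[g]=\phi[g_n]$ is a mixture of the numbers $\phi^\xi_{\Lambda_n}[g_n]$. By \eqref{eq:avg}, $\phi[g]=\phi^1_p[g]$. So $\phi=\phi^1_p$.

Every subsequential limit of the torus measures is a translation-invariant Gibbs measure, so these measures converge to $\phi^1_p$. If $d=2$, the dual of $\phi^0_{\Lambda_n}$ is a wired measure with edge-weight $p^*$. By Theorem~\ref{thm:limit}, it converges to a translation-invariant limit. The free measures therefore converge to a translation-invariant Gibbs measure, which must be $\phi^1_p$.

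\paragraph{Second item.} Set $s=\log(p/(1-p))$. The derivative of $\phi^1_{\Lambda_n}[g_n]$ with respect to $s$ is the covariance of $g_n$ and $|\omega|$. By Proposition~\ref{prop:conc}, their variances are at most $Cn^{-d}$ and $Cn^d$ respectively. The derivative is thus bounded uniformly in $n$ and $s$, and $\phi^1_p[g]$ is a Lipschitz function of $s$.

Up to an explicit smooth term, the free energy is the limit of
\[
\frac1{|E(\Lambda_n)|}\log\sum_\omega e^{s|\omega|}q^{k(\omega)},
\]
and this limit does not depend on the boundary condition \cite[Section~4.5]{Gri06}. With wired conditions, the derivative in $s$ is the mean density of open edges. This density is bounded and converges to $\phi^1_p[e\text{ open}]$, which is continuous in $p$. The free energy is therefore continuously differentiable.

\paragraph{Third item.} If $A$ contains $\Lambda_r$, then $\phi^1_A[0\lr A^c]\le\phi^1_A[0\lr\partial\Lambda_r]$. Let $A$ increase to $\Z^d$, and then let $r\to\infty$. We obtain $\inf_A\phi^1_A[0\lr A^c]\le\phi^1_p[0\lr\infty]=0$, and Proposition~\ref{prop:crit} applies. \qed

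\subsection{Proof of Corollary~\ref{cor:cont}}

For every $n$,
\[
\theta(p)\le\phi^1_p[0\lr\partial\Lambda_n]\qquad\text{and}\qquad\chi(p)\ge\phi^1_p\big[\,|\mathsf C|\,\one_{|\mathsf C|\le n}\big].
\]
The right sides are expectations of local functions, so they are continuous in $p$ by Theorem~\ref{thm:unique}. At $p=\psd$, they tend to $0$ and $\infty$ respectively as $n\to\infty$, by Theorem~\ref{thm:sd}. \qed

\subsection{Proof of Corollary~\ref{cor:neg}}

Set $z(K)=Z(V\setminus K)$. By Theorem~\ref{thm:pos}, $\log(z(K)/z(\emptyset))$ is the total $\mu$-mass of the sets meeting $K$. Hence $z$ is increasing, and
\begin{equation}\label{eq:sub}
z(K_1\cup K_2)\,z(K_1\cap K_2)\le z(K_1)\,z(K_2).
\end{equation}
Let $F$ be a non-empty set of edges, $K=K(F)$ and $p^F=\prod_{e\in F}p_e$. The number $k_{V\setminus K}$ does not depend on the edges of $F$. We always have $k\ge1+k_{V\setminus K}$, with equality when $F$ is connected and open. Therefore
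\[
\phi_G[F\text{ open}]\le p^F\,\frac{q\,z(K)}{z(\emptyset)},
\]
with equality when $F$ is connected. Apply this to $F_1$, $F_2$ and $F_1\cup F_2$, with $K_i=K(F_i)$, and use \eqref{eq:sub}:
\[
\phi_G[F_1\cup F_2\text{ open}]\le\frac{z(\emptyset)}{q\,z(K_1\cap K_2)}\ \phi_G[F_1\text{ open}]\,\phi_G[F_2\text{ open}].
\]
The prefactor equals $1/q$ if $K_1\cap K_2$ is empty. It is at most $1$ if $K_1\cap K_2$ contains a vertex $y$, because $z(\{y\})=z(\emptyset)/q$.

The latter inequality survives the limit $q\to0$. Taking $p_e/(1-p_e)=\beta_eq$ yields forests with weights $\beta_e$, and keeping $p_e$ fixed yields connected spanning subgraphs. \qed

\subsection{Proof of Corollary~\ref{cor:forest}}

Let $q\to0$ with $p/(1-p)=\beta q$. For finite $A$, the measure $\phi^1_A$ tends to the wired arboreal gas, and $q^{-|A|}Z(A)$ tends to its partition function, which is at least $1$. By M\"obius inversion, the limits
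\[
\mu_0(\{x\})=\lim_{q\to0}\big(\mu(\{x\})+\log q\big),\qquad\mu_0(U)=\lim_{q\to0}\mu(U)\quad\text{for }|U|\ge2
\]
exist and are finite. For $|U|\ge2$ they are non-negative, by Theorem~\ref{thm:pos}. Letting $q\to0$ in \eqref{eq:mass} gives
\[
\sum_{U:\ x\in U\subset A,\ |U|\ge2}\mu_0(U)\le-\mu_0(\{x\})
\]
for every finite $A$ containing $x$. The same holds for the limits $\mu_0^F$ of $\mu^F$. Formula \eqref{eq:closed} passes to the limit, with $\mu_0-\mu_0^F$ in the exponent and prefactor $1$. The exponent is again a partial sum of an absolutely convergent series, and we conclude as for Theorem~\ref{thm:limit}. \qed

\begin{thebibliography}{DGHMT21}\small

\bibitem[ADHLM26]{ADHLM26} E. Averous, H. Duminil-Copin, T. He, P. Lammers and I. Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507, 2026.

\bibitem[BCHS21]{BCHS21} R. Bauerschmidt, N. Crawford, T. Helmuth and A. Swan. Random spanning forests and hyperbolic symmetry. \emph{Comm. Math. Phys.} 381, 2021.

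\bibitem[Bax73]{Bax73} R. J. Baxter. Potts model at the critical temperature. \emph{J. Phys. C} 6, 1973.

\bibitem[BKW76]{BKW76} R. J. Baxter, S. B. Kelland and F. Y. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. \emph{J. Phys. A} 9, 1976.

\bibitem[BD12]{BD12} V. Beffara and H. Duminil-Copin. The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. \emph{Probab. Theory Related Fields} 153, 2012.

\bibitem[BFO25]{BFO25} V. Beffara, C. Faipeur and T. Oke. A new bound for the critical point of the FK model for $q<1$. Preprint, 2025.

\bibitem[BH20]{BH20} P. Br\"and\'en and J. Huh. Lorentzian polynomials. \emph{Ann. of Math.} 192, 2020.

\bibitem[BK89]{BK89} R. M. Burton and M. Keane. Density and uniqueness in percolation. \emph{Comm. Math. Phys.} 121, 1989.

\bibitem[CMRU20]{CMRU20} J.-R. Chazottes, J. Moles, F. Redig and E. Ugalde. Gaussian concentration and uniqueness of equilibrium states in lattice systems. \emph{J. Stat. Phys.} 181, 2020.

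\bibitem[CGM21]{CGM21} M. Cryan, H. Guo and G. Mousa. Modified log-Sobolev inequalities for strongly log-concave distributions. \emph{Ann. Probab.} 49, 2021.

\bibitem[DGHMT21]{DGHMT21} H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu and V. Tassion. Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54, 2021.

\bibitem[DKMO24]{DKMO24} H. Duminil-Copin, A. Karrila, I. Manolescu and M. Oulamara. Delocalization of the height function of the six-vertex model. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem[DST17]{DST17} H. Duminil-Copin, V. Sidoravicius and V. Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.

\bibitem[FK72]{FK72} C. M. Fortuin and P. W. Kasteleyn. On the random-cluster model. I. \emph{Physica} 57, 1972.

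\bibitem[GL25]{GL25} A. Glazman and P. Lammers. Delocalisation and continuity in 2D: loop $O(2)$, six-vertex, and random-cluster models. \emph{Comm. Math. Phys.} 406, 2025.

\bibitem[GP14]{GP14} I. Gorodezky and I. Pak. Generalized loop-erased random walks and approximate reachability. \emph{Random Structures Algorithms} 44, 2014.

\bibitem[Gri06]{Gri06} G. Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem[GW04]{GW04} G. Grimmett and S. Winkler. Negative association in uniform forests and connected graphs. \emph{Random Structures Algorithms} 24, 2004.

\bibitem[GJ19]{GJ19} H. Guo and M. Jerrum. A polynomial-time approximation algorithm for all-terminal network reliability. \emph{SIAM J. Comput.} 48, 2019.

\bibitem[HH24]{HH24} N. Halberstam and T. Hutchcroft. Uniqueness of the infinite tree in low-dimensional random forests. \emph{Probab. Math. Phys.} 5, 2024.

\bibitem[Kah00]{Kah00} J. Kahn. A normal law for matchings. \emph{Combinatorica} 20, 2000.

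\bibitem[KK26]{KK26} F. R. Klausen and N. Kravitz. Half-plane non-coexistence without FKG. arXiv:2602.12261, 2026.

\bibitem[Lis21]{Lis21} M. Lis. On delocalization in the six-vertex model. \emph{Comm. Math. Phys.} 383, 2021.

\bibitem[OAI26a]{OAI26a} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, github.com/openai/math, October 2026.

\bibitem[OAI26b]{OAI26b} OpenAI. Self-dual random-cluster interfaces below one. Preprint, github.com/openai/math, September 2026.

\bibitem[Par26]{Par26} H. Park. The $q<1$ random-cluster model on wired trees: uniqueness and negative dependence. arXiv:2608.08565, 2026.

\bibitem[Pem00]{Pem00} R. Pemantle. Towards a theory of negative dependence. \emph{J. Math. Phys.} 41, 2000.

\bibitem[SS05]{SS05} A. D. Scott and A. D. Sokal. The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma. \emph{J. Stat. Phys.} 118, 2005.

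\bibitem[She85]{She85} J. B. Shearer. On a problem of Spencer. \emph{Combinatorica} 5, 1985.

\bibitem[Wag08]{Wag08} D. G. Wagner. Negatively correlated random variables and Mason's conjecture for independent sets in matroids. \emph{Ann. Comb.} 12, 2008.

\end{thebibliography}

\end{document}
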